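\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hilb}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\deb}{\bar\partial}
\newcommand{\K}{K\"ahler}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sy}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\title[Berezin quantization of strictly pseudoconvex domains]{Berezin quantization and balanced metrics of strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D50; 32Q15; 32A36; 32T15}
\keywords{K\"ahler metrics; Berezin quantization; balanced metrics; strictly pseudoconvex domain}

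\begin{abstract}
We prove that every smoothly bounded strictly pseudoconvex domain of $\C^n$ carries a complete balanced metric at each level $\lambda>n$, and that these metrics give a Berezin quantization of the Cheng--Yau metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain and put $dd^c=\frac{i}{2\pi}\de\deb$. For a smooth strictly plurisubharmonic function $\psi$ on $\Omega$ write $\omega_\psi=dd^c\psi$ and $dV_\psi=\omega_\psi^n/n!$. Let $\hilb_\psi$ be the space of holomorphic functions in $L^2(e^{-\psi}dV_\psi)$, and $K_\psi$ its reproducing kernel. Berezin's quantization \cite{berezin} of a \K\ form $\omega=dd^c\Phi$ takes $\psi=\lambda\Phi$, with $\lambda$ large, and rests on two conditions:
\begin{enumerate}
\item the function $\ep_\psi(x)=e^{-\psi(x)}K_\psi(x,x)$ is a positive constant;
\item if $D_\psi(x,y)=\psi(x,\bar x)+\psi(y,\bar y)-\psi(x,\bar y)-\psi(y,\bar x)$ is Calabi's diastasis, then $e^{-D_\psi}$ extends to $\Omega\times\Omega$, is at most $1$, and equals $1$ only on the diagonal.
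\end{enumerate}

Loi and Mossa verified both conditions for homogeneous bounded domains \cite{LM1}, and later for all contractible homogeneous \K\ manifolds \cite{LM2}. Nonhomogeneous examples were found by Feng and Tu \cite{FT} (see also \cite{BFT}). They are Hartogs-type domains over homogeneous bases, whose kernels can be computed explicitly. On a general strictly pseudoconvex domain, quantizations have been obtained by asking for (1) only asymptotically; see Engli\v s \cite{E96,E02} and, for the Toeplitz calculus, \cite{ILMM}. Whether such a domain has any metric satisfying (1) exactly was studied by Engli\v s \cite{E06} and is recorded as an open problem in \cite{BEY}.

We answer this question and extend the theorem of \cite{LM1} as follows.

\begin{thm}\label{main}
Let $\Omega$ be a product of bounded domains, each either homogeneous or strictly pseudoconvex with smooth boundary. Let $\omega=dd^c\Phi$ be the product of homogeneous \K\ forms on the factors of the first kind and of the Cheng--Yau forms on the others. There are a number $\lambda_0$ and, for every real $\lambda>\lambda_0$, a complete \K\ form $dd^c\Phi_\lambda$ such that:
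\begin{itemize}
\item[(i)] $\lambda\Phi_\lambda$ satisfies conditions {\rm(1)} and {\rm(2)};
\item[(ii)] $\Phi_\lambda-\Phi$ and each of its covariant derivatives are $O(1/\lambda)$, uniformly on $\Omega$, as $\lambda\to\infty$ through the integers;
\item[(iii)] the covariant symbols of the spaces $\hilb_{\lambda\Phi_\lambda}$ define a Berezin quantization of $(\Omega,\omega)$.
\end{itemize}
If $\Omega$ is homogeneous, then $\Phi_\lambda=\Phi$. If $\Omega\subset\C^n$ is strictly pseudoconvex, then one can take $\lambda_0=n$.
\end{thm}

The homogeneous case is the result of \cite{LM1}, which we use. In the strictly pseudoconvex case the potential has to depend on $\lambda$: the Cheng--Yau metric itself satisfies (1) for all large $\lambda$ only on the ball (Remark \ref{needed}). A metric satisfying (1) is called \emph{balanced} \cite{D,AL}, so (i) and (ii) form a noncompact counterpart of Donaldson's theorem \cite{D}.

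There are two more sections. In Section \ref{balsec} we solve the Dirichlet problem for balanced metrics in the whole range $\lambda>n$, which is optimal. We minimize a Hilbert--Schmidt version of the convex functional of Zhang \cite{Z} and Donaldson. Its Hessian is estimated by adapting an argument of Donaldson and of Phong and Sturm \cite{PS}. Its growth comes from Lech's inequality \cite{lech}, whose role in stability goes back to Mumford \cite{M}. A model problem for infinite-dimensional balanced embeddings was solved, by a gradient flow, by J. Sun and S. Sun \cite{SS}. In Section \ref{quant} we let $\lambda\to\infty$, following the scheme of \cite{D}, and prove Theorem \ref{main}.

\section{Balanced metrics for strictly pseudoconvex domains}\label{balsec}

In this section $\Omega\subset\C^n$ is bounded and strictly pseudoconvex, with $C^\infty$ boundary. A \emph{defining function} is a function $\rho\in C^\infty(\bar\Omega)$, positive in $\Omega$ and vanishing exactly to first order on $\de\Omega$, such that $\Phi=-\log\rho$ is strictly plurisubharmonic. The last requirement is automatic near $\de\Omega$. In the interior we arrange it, whenever needed, by a regularized maximum with $|z|^2+C$.

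The following facts are standard \cite{CY}. The metric $\omega_\Phi$ is complete, and $dV_\Phi=\pi^{-n}J\rho^{-n-1}d\mathrm{vol}$ with $J$ smooth and positive on $\bar\Omega$. At the boundary, $|\de\Phi|\to1$ and $\Ric+(n+1)\omega_\Phi\to0$. The metric has bounded geometry: there are holomorphic charts $B_\alpha$, modelled on the unit ball and with bounded overlap, in which it is uniformly equivalent to the Euclidean metric and has bounded derivatives of all orders. We may assume that the concentric balls $\frac14B_\alpha$ cover $\Omega$.

We write $\Delta$ for the trace of $\de\deb$ in the metric under consideration, and $v=O_\infty(\rho^s)$ if $v$ and all its covariant derivatives are $O(\rho^s)$. Since $\Delta\Phi=n$ and $|\de\Phi|$ is bounded, integration by parts gives
\begin{equation}\label{cheeger}
\int_\Omega|v|\le C\int_\Omega|dv|\quad(v\in W^{1,1}),\qquad
\int_\Omega v^2\le C\int_\Omega|dv|^2\quad(v\in W^{1,2}),
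\end{equation}
for $\omega_\Phi$ and for every uniformly equivalent metric.

\medskip\noindent{\bf Definition.} {\em A smooth strictly plurisubharmonic function $\psi$ is \emph{$\lambda$-admissible} if, for some defining function $\rho$, the metric $\omega_\psi$ is uniformly equivalent to $\omega_\Phi$, the function $u=\psi-\lambda\Phi$ tends to $0$ at $\de\Omega$, and $u$ and $|dd^cu|$ belong to $L^2(dV_\Phi)$. It is \emph{balanced} if it satisfies {\rm(1)}.}

\begin{thm}\label{dirichlet}
Let $r$ be a defining function and $\lambda>0$. A balanced $\lambda$-admissible function $\psi$ with $\psi+\lambda\log r\to0$ at $\de\Omega$ exists if and only if $\lambda>n$. It is then unique, it satisfies {\rm(2)}, and
\[
\ep_\psi=c_\lambda:=\prod_{j=1}^n\Bigl(1-\frac j\lambda\Bigr).
\]
\end{thm}

For $\lambda\le n$ the weight of $\hilb_\psi$ is at least a multiple of $\rho^{-1}$, so $\hilb_\psi=\{0\}$. From now on we fix $\lambda>n$ and put $c=c_\lambda$ and $\ell=\lfloor n/2\rfloor+1$. Note that $0<c<1$, that $\ell\le n$, and that $\rho^s\in L^2(dV_\Phi)$ exactly when $s>n/2$. The letters $C,\delta$ denote positive constants which may change from line to line.

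We first solve the equation at the boundary. We use Engli\v s' form of Fefferman's expansion \cite{E08}: for a weight $\rho^{\lambda-n-1}e^{v}$ with $v\in C^\infty(\bar\Omega)$, the kernel is
\[
a(x,y)\rho(x,y)^{-\lambda}+b(x,y),
\]
with $b$ replaced by $b\log\rho(x,y)$ if $\lambda$ is an integer. Here $a,b\in C^\infty(\bar\Omega\times\bar\Omega)$, $\rho(x,y)$ is an almost sesquianalytic extension of $\rho$, and $a(x,x)=\frac{\Gamma(\lambda)}{\pi^n\Gamma(\lambda-n)}Je^{-v}$ on $\de\Omega$. Consequently
\[
\ep_{\lambda\Phi}=a_\rho+O_\infty(\rho^n),\qquad a_\rho\in C^\infty(\bar\Omega),\qquad a_\rho|_{\de\Omega}=c .
\]

\begin{lem}\label{formal}
Let $1\le k<n$, $\mu=k(n-k)$, $v\in C^\infty(\bar\Omega)$, and let $\rho'=\rho\exp(-\rho^kv)$ be a defining function. Then $a_{\rho'}-a_\rho=c\,m_k\rho^kv+O(\rho^{k+1})$, where
\[
m_k=(\lambda+\mu)\prod_{j=1}^k\Bigl(1-\frac{n-k}{\lambda-j}\Bigr)-\lambda<0 .
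\]
Hence there is a defining function $\rho$ with $\rho/r=1$ on $\de\Omega$ and $\ep_{\lambda\Phi}=c+O_\infty(\rho^\ell)$, and it is unique up to a factor $1+O(\rho^\ell)$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the Berezin transform of $\hilb_{\lambda\Phi}$. Insert the expansion above in the integral $\mathcal B(\rho^sv)(x)$ and dilate anisotropically by $\rho(x)$. For $0<s<\lambda$, dominated convergence reduces it to the Forelli--Rudin integral of the model domain, and
\[
\mathcal B(\rho^sv)=\bigl(b_sv+o(1)\bigr)\rho^s,\qquad b_s=\frac{\Gamma(\lambda-s)\Gamma(\lambda-n+s)}{\Gamma(\lambda)\Gamma(\lambda-n)} .
\]
Since $\Delta(\rho^kv)=-\mu\rho^kv+O(\rho^{k+1})$, passing to $\rho'$ multiplies the weight by $1+q$, where $q=-(\lambda+\mu)\rho^kv+O(\rho^{k+1})$. The kernel on the diagonal is therefore multiplied by the covariant symbol of $(1+T_q)^{-1}$, where $T_q$ is the Toeplitz operator. This symbol is $1-\mathcal Bq+O(\mathcal B(q^2))$. The case $s=k+\frac12$ shows that all error terms are $o(\rho^k)$.

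This gives the formula, since $b_k$ is the product in the statement and $a_{\rho'}-a_\rho$ is smooth. Moreover $b_k<e^{-\mu/\lambda}<(1+\mu/\lambda)^{-1}$, so $m_k<0$. The last assertion follows by induction on $k<\ell$.
\end{proof}

Fix such a $\rho$ and an orthonormal basis $(s_j)$ of $\hilb_{\lambda\Phi}$. Put
\[
\kappa(x)=(s_j(x))_j\in\ell^2,\qquad k_x=\kappa(x)/\|\kappa(x)\|,\qquad \psi_0=\log\|\kappa\|^2 ,
\]
and let $\omega_0$, $dV_0$ be the forms attached to $\psi_0$. The space contains the polynomials, so $\omega_0>0$. Also $\psi_0-\lambda\Phi-\log c=O_\infty(\rho^\ell)$. Thus $\omega_0$ has bounded geometry, satisfies \eqref{cheeger}, and has $\Ric\le-\delta\omega_0$ outside a compact set $K_0$.

For an operator $S$ on $\ell^2$ put $\sy S(x)=\sy{Sk_x,k_x}$, and let $\|S\|_p$ be its Schatten norms. Let $P_v$ be the orthogonal projection onto $\C v$. The operator $M_0=\int P_{k_x}dV_0$ is a Toeplitz operator with positive symbol $c^{-1}+O(\rho^\ell)$, so $\delta\le M_0\le C$.

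On each chart, multiply $\kappa$ by a nonvanishing holomorphic function so that its norm is bounded above and below, uniformly in $\alpha$. Cauchy's estimates give, on $\frac34B_\alpha$,
\begin{equation}\label{cauchy}
|\nabla^j\sy S|^2\le C_j\int_{B_\alpha}\|Sk_y\|^2dV_0,\qquad
|\nabla^j\sy S|\le C_j\int_{B_\alpha}\sy SdV_0\ \text{ if }S\ge0 .
\end{equation}
Since $\int\sy SdV_0=\tr(SM_0)$, it follows that $\|\nabla^j\sy S\|_{L^p}\le C_j\|S\|_p$ for $p=1,2,\infty$. These derivatives tend to $0$ at $\de\Omega$ if $\|S\|_2<\infty$. By duality, $\|\int aP_{k_x}dV_0\|_2\le C\|a\|_{L^2}$. In particular $G_0=M_0-c^{-1}$ is Hilbert--Schmidt.

Let $\PP=\{e^A: A=A^*,\ \|A\|_2<\infty\}$. This is a complete $\mathrm{CAT}(0)$ space, with geodesics $Q^{1/2}e^{tA}Q^{1/2}$ and $d(1,e^A)=\|A\|_2$ \cite{Lar}. For $Q\in\PP$ let $\psi_Q=\psi_0+\log\sy Q$, with forms $\omega_Q$, $dV_Q$, and put
\[
G(Q)=\int P_{Q^{1/2}k_x}dV_Q-c^{-1}=Q^{1/2}\Bigl(\int P_{k_x}\frac{dV_Q}{\sy Q}\Bigr)Q^{1/2}-c^{-1}.
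\]
By the estimates above, $G$ takes Hilbert--Schmidt values and is Lipschitz on bounded sets, and $\psi=\psi_Q-\log c$ is $\lambda$-admissible. The components of $Q^{1/2}\kappa$ span a dense subspace of $\hilb_\psi$, and they are orthonormal exactly when $G(Q)=0$. So $G(Q)=0$ if and only if $K_\psi(x,x)=ce^{\psi(x)}$.

When $Q-1$ is of trace class, define
\[
E(Q)=\frac1{(n+1)!}\sum_{k=0}^n\int\log\sy Q\ \omega_Q^k\wedge\omega_0^{n-k},\qquad F(Q)=E(Q)-c^{-1}\log\det Q .
\]
The usual integrations by parts are valid, because the metric is complete and all derivatives of $\log\sy Q$ are bounded and integrable. They give
\begin{equation}\label{cocycle}
F(Q)-F(Q')=\frac1{(n+1)!}\sum_{k=0}^n\int\log\frac{\sy Q}{\sy{Q'}}\,\omega_Q^k\wedge\omega_{Q'}^{n-k}-c^{-1}\log\det(QQ'^{-1}).
\end{equation}
Along $Q_t=Q^{1/2}e^{tA}Q^{1/2}$ they give
\begin{equation}\label{variation}
\frac d{dt}\Big|_{t=0}F(Q_t)=\tr(AG(Q)),\qquad \frac{d^2}{dt^2}F(Q_t)=\int\nu^2dV_{Q_t}.
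\end{equation}
Here $\kappa_t=e^{tA/2}Q^{1/2}\kappa$, and $\nu\|\kappa_t\|$ is the distance of $A\kappa_t$ from the span of $\kappa_t$ and its first derivatives. Indeed $w=\frac d{dt}\psi_{Q_t}$ equals $\sy{A\kappa_t,\kappa_t}/\|\kappa_t\|^2$, the second derivative of $F$ is $\int(\dot w-|\de w|^2)dV_{Q_t}$, and
\begin{equation}\label{pyth}
\|A\kappa_t\|^2/\|\kappa_t\|^2=w^2+|\de w|^2+\nu^2 .
\end{equation}

By \eqref{variation}, $F$ is Lipschitz on bounded sets for the Hilbert--Schmidt metric. It therefore extends to a convex $C^1$ function on $\PP$, with $F(1)=0$. By continuity, \eqref{variation} remains true, and so does \eqref{cocycle} when $Q-Q'$ has finite rank. For commuting $A,A'$, convexity reads
\begin{equation}\label{convex}
F(e^{A+A'})\ge F(e^A)+\tr\bigl(A'G(e^A)\bigr).
\end{equation}

Our aim is to show that $\{F\le0\}$ is bounded. The first lemma controls the positive eigenvalues.

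\begin{lem}\label{positive}
If $F(e^A)\le0$, then $A\le C\log(2+\|A\|_2)$.
\end{lem}

\begin{proof}
Let $T=\|A\|_2$. Suppose that the top eigenvalue $a$ of $A$ is at least $2$. Let $\xi$ be a unit eigenvector for it, and put $p=\sy{P_\xi}$, $v_s=\log(1+e^sp)$ and $Y(s)=\int v_sdV_0$.

We claim that $Y(s)\ge\delta e^{\delta s}$ for $s\ge0$, uniformly in $\xi$. Put $\sigma=1-e^{-v_s}$, so that $Y'=\int\sigma dV_0$. Since $\psi_0+\log p$ is plurisubharmonic, $\Delta v_s\ge-n\sigma$. Hence \eqref{cheeger} gives $\int v_s^2\le C\int v_s\sigma$, and so $\int v_s^2\le C\int\sigma^2\le CY'$. As $v_s\le2\sigma+v_s^2$, we obtain $Y\le CY'$. Finally $Y(0)\ge\delta\int p\,dV_0\ge\delta$, which proves the claim.

Apply \eqref{cocycle} to $Q=e^A$ and $Q'=e^{\min(A,1)}$. We have $\log(\sy Q/\sy{Q'})\ge v_{a-2}\ge0$ and $\log\det(QQ'^{-1})\le T^2$. By \eqref{convex}, $F(Q')\ge-T\|G_0\|_2$. By \eqref{cauchy}, $dV_{Q'}\ge\frac12dV_0$ outside a set of $dV_0$-volume at most $C\|Q'-1\|_2^2\le CT^2$, and on that set $v_{a-2}\le T$. Keeping only the term $k=0$ of the sum, we get
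\[
0\ge F(Q)\ge\delta Y(a-2)-CT^3\ge\delta e^{\delta a}-CT^3. \qedhere
\]
\end{proof}

The second lemma bounds the Hessian from below. For $0<\eta\le1$ let $\Theta(s)=\eta(\sqrt{\eta^2+s^2}-\eta)$, which is comparable to $\min(s^2,\eta|s|)$.

\begin{lem}\label{hessian}
There are constants $\delta_0,\delta,C$, independent of $\eta$, with the following property. Let $B\le1$ be Hilbert--Schmidt, with eigenvalues $b_i$, and let $g=e^{B/2}$. Let $Z$ be the union of the charts $B_\alpha$ which meet $K_0$ or satisfy $\int_{B_\alpha}\|(g^2-1)k_y\|^2dV_0\ge\delta_0$. Then $\int_ZdV_0\le C\bigl(1+\sum_i\min(1,b_i^2)\bigr)$, and
\[
\frac{d^2}{dt^2}\Big|_{t=1}F(e^{tB})\ \ge\ \delta\tr\Theta(Bg)-C\int_Z\Theta(\|Bgk_x\|)\,dV_0 .
\]
\end{lem}

\begin{proof}
The volume bound follows from $\int\|(g^2-1)k_y\|^2dV_0\le C\|g^2-1\|_2^2$. Call the remaining charts good. Take a partition of unity with bounded derivatives subordinate to the balls $\frac12B_\alpha$, and let $\chi$ be the sum of the terms with good index. Then $\chi=1$ outside $Z$.

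We work with the metric $\omega_{e^B}$ and with $\kappa'=g\kappa$. Let $w,\nu$ be as in \eqref{pyth} for $A=B$, let $X$ be the $(1,0)$-gradient of $w$, and let $f=\|B\kappa'\|/\|\kappa'\|$. Choose $\delta_0$ small. By \eqref{cauchy}, on $\frac34B_\alpha$ for good $\alpha$, the metric and the Gram matrix of $\kappa',\de_i\kappa'$ are $C^2$-close to those for $g=1$ and have bounded derivatives. In particular $\Ric\le-\delta$ there.

Let $\Pi$ be the orthogonal projection onto the holomorphic bundle spanned by $\kappa'$ and the $\de_i\kappa'$. The map $Y=B\kappa'$ is holomorphic, and $\Pi Y\equiv\sum X^i\de_i\kappa'$ modulo $\kappa'$. Since $(\deb\Pi)\Pi=0$, the part $Y^\perp=Y-\Pi Y$ satisfies
\[
\deb(\Pi Y)=(\deb\Pi)Y^\perp=-\deb Y^\perp .
\]
Interior estimates for this elliptic system bound $Y^\perp$ and its first derivatives on $\frac12B_\alpha$ by the $L^2$ norm of $\nu$ on $\frac34B_\alpha$. Hence $\int\chi|\deb^*\deb X|^2\le C\int\nu^2$.

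Put $R=\sqrt{\eta^2+|X|^2}$. The Bochner formula for vector fields and the convexity of $R$ as a function of $X$ give, on the support of $\chi$,
\[
\Delta\Theta(|X|)\ge\frac\eta R\bigl(\delta|X|^2-C|X||\deb^*\deb X|\bigr)\ge\delta\,\Theta(|X|)-C|\deb^*\deb X|^2 .
\]
Multiply by $\chi$ and integrate by parts, which is allowed because all derivatives of $w$ are in $L^2$. With $\mathcal E=\int\nu^2+\int_Z\Theta(\|Bgk_x\|)dV_0$, we get $\int\chi\Theta(|X|)\le C\mathcal E$.

Next apply \eqref{cheeger} to $\chi\Theta(w)$. For every $\tau>0$ we have $|\Theta'(w)||X|\le\tau\Theta(w)+C_\tau\Theta(|X|)$, so $\int\chi\Theta(w)\le C\mathcal E$. By \eqref{pyth}, $\int\chi\Theta(f)\le C\mathcal E$, and therefore $\int_\Omega\Theta(\|Bgk_x\|)dV_0\le C\mathcal E$. Finally, $y\mapsto\Theta(\sqrt y)$ is concave, so $\Theta(\|Bgk_x\|)\ge\sy{\Theta(Bg)}(x)$. Integrating and using $M_0\ge\delta$ completes the proof.
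\end{proof}

The next two lemmas concern negative operators of finite rank. In the first it is essential that the constant does not depend on the size of the eigenvalues.

\begin{lem}\label{tracenorm}
If $B\le0$ has rank $N$, then $\|G(e^B)-G_0\|_1\le CN$.
\end{lem}

\begin{proof}
Let $P$ be the projection onto the range of $B$, and put $p=\sy P$, $g=e^{B/2}$, $Q=e^B$. Then $\int p\,dV_0\le CN$, $p\to0$ at $\de\Omega$, and the derivatives of $p$ are bounded independently of $P$. On $\{p\le\frac12\}$ we have $\frac12\le\sy Q\le1$ and $\omega_Q\le C\omega_0$.

Let $\chi$ be a fixed cut-off function of $p$, equal to $1$ for $p\ge\frac12$ and to $0$ for $p\le\frac14$. By Stokes' theorem,
\[
\int\chi\,(\omega_Q^n-\omega_0^n)=\int\log\sy Q\,dd^c\chi\wedge\sum_{k=0}^{n-1}\omega_Q^k\wedge\omega_0^{n-1-k}=O(N).
\]
So the set $Z=\{p\ge\frac12\}$ has volume $O(N)$ for both $dV_0$ and $dV_Q$. It therefore contributes $O(N)$ in trace norm to the integrals defining $G_0$ and $G(Q)$.

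Outside $Z$, the function $dV_Q/(\sy QdV_0)-1$ is bounded by a multiple of the $2$-jet of $\sy{1-Q}$, whose $L^1$ norm is $O(N)$. Thus, up to $O(N)$ in trace norm, $G(Q)-G_0=gTg-T$ with $T=\int_{\Omega\setminus Z}P_{k_x}dV_0$. This operator has rank at most $2N$ and norm at most $C$.
\end{proof}

\begin{lem}\label{lech}
Let $V\subset\ell^2$ be finite-dimensional and let $\gamma>0$. There is $C_{V,\gamma}$ such that $E(e^B)\ge-(1+\gamma)\|B\|_1-C_{V,\gamma}$ for all $B\le0$ with range in $V$.
\end{lem}

\begin{proof}
By convexity, $E(e^{tB})/t$ increases with $t$. By compactness of $\{\|B\|_1=1\}$, it suffices to show that its limit is at least $-\|B\|_1$. By \eqref{cocycle}, $E$ is monotone. So we may assume that the eigenvalues are rational and, after scaling, that they are integers $-m_j$. Choose the basis $(s_j)$ so that it diagonalizes $B$, and put
\[
\Psi(z,\tau)=\log\sum_j|\tau|^{2m_j}|s_j(z)|^2\quad\text{on }\Omega\times\C .
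\]
For $|\tau|^2=e^{-t}$ this is $\psi_{Q_t}$, with $Q_t=e^{tB}$.

The common zero set $Z$ of the $s_j$ with $m_j=0$ is the set $\{p=1\}$ of the previous proof. It is compact and analytic, hence finite. Let $U$ be a union of small balls around its points. We have $-\frac d{dt}E(Q_t)=\int(-\dot\psi_{Q_t})dV_{Q_t}$. Outside $U$, $|\dot\psi_{Q_t}|\le Ce^{-t}p$ and $dV_{Q_t}\le CdV_0$, so that part tends to $0$. Stokes' theorem gives
\[
(n+1)\int_U(-\dot\psi_{Q_t})\,\omega_{Q_t}^n=\int_{U\times\{|\tau|^2<e^{-t}\}}(dd^c\Psi)^{n+1}+o(1),
\]
since the boundary terms over $\de U$ tend to $0$. The right side tends to the sum of the Monge--Amp\`ere masses of $\Psi$ at the points $(z,0)$, $z\in Z$.

Let $I_z\subset\mathcal O_{(z,0)}$ be the ideal generated by the $\tau^{m_j}s_j$. Finitely many of them generate it. By Demailly's comparison theorem and his formula for the multiplicity \cite{Dem}, the mass at $(z,0)$ is at most the Hilbert--Samuel multiplicity $e(I_z)$. Lech's inequality \cite{lech} states that $e(I_z)\le(n+1)!\dim\mathcal O_{(z,0)}/I_z$.

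Polynomials in $(z,\tau)$ map onto $\bigoplus_z\mathcal O_{(z,0)}/I_z$, and every polynomial in $z$ is a convergent series in the $s_j$. So this space is spanned by the $\tau^ls_j$ with $0\le l<m_j$, and its dimension is at most $\sum m_j=\|B\|_1$. Hence $\lim\frac d{dt}E(Q_t)\ge-\|B\|_1$.
\end{proof}

\begin{prop}\label{bounded}
The set $\{F\le0\}$ is bounded in $\PP$.
\end{prop}

\begin{proof}
Suppose not. Then there are $A_j$ with $\|A_j\|_2=1$, and $T_j\to\infty$, such that $f_j(t)=F(e^{tA_j})\le0$ on $[0,T_j]$. By Lemma \ref{positive}, the positive part of $A_j$ tends to $0$ in operator norm. So Lemma \ref{hessian} applies to $B=tA_j$ for bounded $t$ and large $j$.

Let $a_{1j}\ge a_{2j}\ge\dots$ be the eigenvalues of the negative part of $A_j$, in absolute value. After passing to a subsequence, $a_{ij}\to a_i$ for every $i$, and $A_j\to A_\infty$ weakly.

\smallskip
\emph{Step 1: $A_\infty\ne0$.} Otherwise $|A_j|\to0$ weakly, so $\|A_jk_x\|\to0$ for every $x$. For $t\le t_0$, with $t_0$ small and fixed, the set $Z$ of Lemma \ref{hessian} consists of the finitely many charts meeting $K_0$. With $\eta=1$ the lemma gives $f_j''\ge\delta-o(1)$ on $(0,t_0]$. Since $f_j'(0)=\tr(A_jG_0)\to0$, we get $f_j(t_0)>0$ for large $j$, a contradiction.

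\smallskip
\emph{Step 2: $\sum a_i<\infty$.} For $B\le1$ we have $\|Bg\|\le C$, so $\Theta(\|Bgk_x\|)\le C\eta$. Let $\beta_i$ be the absolute values of the eigenvalues of $A_j$. Lemma \ref{hessian} gives
\[
t^2f_j''(t)\ge\sum_i\phi(t\beta_i)-C,\qquad \phi(b)=\delta\min(b^2,\eta b)\mathbf 1_{b\le1}-C\eta\min(1,b^2).
\]
Put $I(y)=\int_0^y\phi(b)b^{-2}db$. Then $I(y)\ge\eta\,(\delta\log\frac1\eta-2C)\min(y,1)$ and $I(y)\le Cy$. Fix $\eta$ so small that the bracket is positive. Integrating over $[1,T]$ and using $\sum\beta_i^2=1$, we find
\[
f_j'(T)-f_j'(1)\ge\delta\sum_i\beta_i\min(T\beta_i,1)-C .
\]
By convexity, the left side is at most $2\|G_0\|_2$ once $T_j\ge2T$. Let $j\to\infty$ and then $T\to\infty$.

\smallskip
\emph{Step 3: truncation.} Take $0<a<\|A_\infty\|$, different from all the $a_i$, and let $N(a)=\#\{i:a_i>a\}$. For large $j$, the operator $B_j=\min(A_j+a,0)$ has rank $N=N(a)$, and $\|A_j-B_j\|\le a$, $\|A_j-B_j\|_2\le1$. By \eqref{convex} and Lemma \ref{tracenorm}, for $t\le T_j$,
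\begin{equation}\label{upper}
F(e^{tB_j})\le f_j(t)-t\tr\bigl((A_j-B_j)G(e^{tB_j})\bigr)\le t\bigl(CaN(a)+\theta(a)\bigr),
\end{equation}
where $\theta(a)=\sup\{|\tr(SG_0)|:\|S\|\le a,\ \|S\|_2\le1\}$. As $a\to0$, we have $\theta(a)\to0$ because $G_0$ is Hilbert--Schmidt, and $aN(a)\to0$ by Step 2.

\smallskip
\emph{Step 4: a lower bound.} Up to an error tending to $0$ in trace norm, $B_j=-U_jbU_j^*$, where $b=\operatorname{diag}(a_i-a)_{i\le N}$ and $U_j:\C^N\to\ell^2$ is an isometry. We may assume that $U_j\to U$ weakly. Put $W_j=U_j-U$, so that $U^*U+W_j^*W_j\to1$. Let $L=\tr(UbU^*)$. Since $-UbU^*$ is the weak limit of $B_j$, we have $L\ge\|A_\infty\|-a$.

Fix $t$ and put $D=1-e^{-tb}$ and
\[
Q_j=1-U_jDU_j^*,\qquad Q'=1-UDU^*,\qquad Q_j''=1-W_jDW_j^* .
\]
As in the lemma of Brezis and Lieb \cite{BL},
\[
E(Q_j)=E(Q')+E(Q_j'')+o(1).
\]
Indeed, the integrand of $E(Q)$ is a Lipschitz function of the $2$-jet of $\sy{Q-1}$ on the relevant range, and it vanishes at $0$. On compact sets $\sy{Q_j}\to\sy{Q'}$ and $\sy{Q_j''}\to1$ smoothly. Outside a large compact set, the $2$-jets of $\sy{Q'-1}$ and $\sy{Q_j-Q_j''}$ have small $L^1$ norm, uniformly in $j$. This follows from Cauchy's estimates, because each of their terms has a factor $\sy{k_x,Ue}$, $e\in\C^N$, which is a fixed $L^2$ function.

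Jensen's trace inequality for the convex function $-\log(1-y)$ gives
\[
\|\log Q'\|_1\le tL,\qquad \|\log Q_j''\|_1\le t(\tr b-L)+o(1).
\]
Let $\gamma=(c^{-1}-1)/2>0$. Lemma \ref{lech}, with $V$ the range of $U$, gives $E(Q')\ge-(1+\gamma)tL-C_a$, with $C_a$ independent of $t$. Also $\log Q_j''\to0$ weakly, so \eqref{convex} gives $F(Q_j'')\ge-o(1)$. That is, $E(Q_j'')\ge-c^{-1}t(\tr b-L)-o(1)$. Since $F(Q_j)=E(Q_j)+c^{-1}t\tr b$, we conclude that
\[
\liminf_jF(e^{tB_j})\ge\gamma tL-C_a .
\]
Compare with \eqref{upper} and let $t\to\infty$. We get $\gamma(\|A_\infty\|-a)\le CaN(a)+\theta(a)$. For small $a$ this contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
A continuous convex function on a complete $\mathrm{CAT}(0)$ space attains its minimum if it has a bounded nonempty sublevel set \cite{Bac}. So $G(Q)=0$ for some $Q\in\PP$. Then $\psi=\psi_Q-\log c$ is admissible and balanced, with $\ep_\psi=c$ and the prescribed boundary values. Moreover
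\[
e^{-D_\psi(x,y)}=\frac{|K_\psi(x,y)|^2}{K_\psi(x,x)K_\psi(y,y)} .
\]
As $\hilb_\psi$ contains the polynomials, (2) follows from the Cauchy--Schwarz inequality.

The zero of $G$ is unique. Indeed, $F$ is constant on the geodesic joining two zeros, so $\nu=0$ along it. As in the proof of Lemma \ref{hessian}, the gradient $X$ of $w$ is then holomorphic. Its length tends to $0$ at $\de\Omega$, hence so do its Euclidean components, and $X=0$ by the maximum principle. Thus $w$ is constant, and it vanishes at the boundary. By \eqref{pyth}, $A\kappa_t\equiv0$, so $A=0$.

Finally, let $\psi=\lambda\Phi'+u$ be any solution, admissible with respect to a defining function $\rho'$. The weights of $\hilb_\psi$ and $\hilb_{\lambda\Phi'}$ differ by a factor $1+q$, bounded above and below, with $q\in L^2$. So $T_q$ is Hilbert--Schmidt, and
\[
\ep_\psi=e^{-u}\,\ep_{\lambda\Phi'}\,(1+v),
\]
where $v$ is the covariant symbol of $(1+T_q)^{-1}-1$. Both $u$ and $v$ lie in $L^2$ and vanish at $\de\Omega$. Hence $\ep_\psi=c$ and $\ep_{\lambda\Phi'}-c\in L^2$, which forces $a_{\rho'}=c+O(\rho^\ell)$. By Lemma \ref{formal}, $\Phi'-\Phi=O_\infty(\rho^\ell)$, so we may take $\rho'=\rho$. Then $K_\psi(x,x)=e^{\psi_Q(x)}$ for some $Q\in\PP$, and the balanced condition says that $G(Q)=0$.
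\end{proof}

\begin{exmp}
On the unit ball, $r=1-|z|^2$ gives the hyperbolic metric. Now take $r=(1-|z|^2)e^{-v}$ near the sphere. If $n\ge2$ and $v$ is not the boundary value of a pluriharmonic function, we obtain a different balanced metric. If $n=1$, then $v$ has a smooth harmonic extension. So on the disc the hyperbolic metric is the only $\lambda$-admissible balanced metric.
\end{exmp}

\section{Berezin quantization and the proof of Theorem \ref{main}}\label{quant}

A \emph{Berezin quantization} of $(\Omega,\omega)$ \cite{berezin,LM1} consists of associative algebras of functions $(\A_\hbar,*)$, where $\hbar$ runs over a set of positive numbers accumulating at $0$, together with an algebra $\A$ of families $f=(f_\hbar)$, $f_\hbar\in\A_\hbar$. Each family must have a limit $\varphi(f)\in C^\infty(\Omega)$ as $\hbar\to0$, these limits must separate points, and
\[
\varphi(f*g)=\varphi(f)\varphi(g),\qquad\varphi\bigl(\hbar^{-1}(f*g-g*f)\bigr)=i\{\varphi(f),\varphi(g)\}.
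\]

From now on $\lambda$ is an integer and $h=1/\lambda$. We use three known results on a complete \K\ metric $dd^c\Phi$ of bounded geometry, with scalar curvature $S$.
\begin{itemize}
\item[(a)] $\ep_{\lambda\Phi}\sim1+\frac12Sh+a_2h^2+\cdots$, uniformly with all derivatives. The coefficients are universal polynomials in the curvature and its covariant derivatives \cite{MM,Lu}.
\item[(b)] $|K_{\lambda\Phi}(x,y)|\,e^{-\lambda(\Phi(x)+\Phi(y))/2}\le Ce^{-\delta\sqrt\lambda\,d(x,y)}$ for large $\lambda$ \cite{MM}.
\item[(c)] Let $f,g$ be smooth and constant outside a compact set. The Toeplitz operators on $\hilb_{\lambda\Phi}$ satisfy $T_fT_g\sim\sum_jh^jT_{C_j(f,g)}$ in operator norm, with symbols of the same kind. Here $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=\frac i{2\pi}\{f,g\}$ \cite[Section 2]{ILMM}.
\end{itemize}
Statements (a) and (b) are uniform over families of metrics with uniformly bounded geometry.

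Let $\Omega$ be strictly pseudoconvex. Let $\Phi_*$ be the Cheng--Yau potential, so that $\det(\de_i\deb_j\Phi_*)=e^{(n+1)\Phi_*}$ and $S=-n(n+1)$. Let $\rho_F$ be Fefferman's defining function, for which $J=1+O(\rho^{n+1})$. Then $\Phi_*+\log\rho_F=O_\infty(\rho^s)$ for all $s<n$ \cite{CY,LeeM}. We first make Lemma \ref{formal} uniform in $\lambda$.

\begin{lem}\label{uniform}
There are defining functions $\rho_h$, depending smoothly on $h\in[0,h_0]$, with $\rho_h=\rho_F$ for $h=0$ and $\rho_h/\rho_F=1$ on $\de\Omega$, such that
\[
|\ep_{-\lambda\log\rho_h}-c_\lambda|\le C\rho^\ell
\]
with $C$ independent of $\lambda$.
\end{lem}

\begin{proof}
We use the Forelli--Rudin construction, as in \cite{E02}. Start with any smooth family $\rho_h$, and put $m=\lambda-n-1$ and $\tilde\rho=\rho_hJ(\rho_h)^{1/m}$. This is again a smooth family of defining functions for small $h$, and the weight of $\hilb_{-\lambda\log\rho_h}$ is $(\lambda/\pi)^n\tilde\rho^m$.

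Let $K_l(z)$ be the diagonal kernel for the weight $\tilde\rho^l$. The Bergman kernel of the strictly pseudoconvex domain $\{|w|^2<\tilde\rho(z)\}\subset\C^{n+1}$, at the points $(z,w)$ and $(z,w')$, equals $\pi^{-1}\sum_{l\ge1}lK_l(z)t^{l-1}$, where $t=w\bar w'$. By Fefferman's expansion \cite{F,BS}, for $|w|=|w'|$ it also equals
\[
\sum_{j=0}^{n+1}A_j(z)(\tilde\rho-t)^{j-n-2}+O\bigl(1+\bigl|\log|\tilde\rho-t|\bigr|\bigr).
\]
The $A_j$ are boundary Taylor coefficients of the expansion. They are locally determined by the jets of $\tilde\rho$, and are smooth in $(h,z)\in[0,h_0]\times\bar\Omega$. The remainder is uniform in $h$, by the stability of the expansion \cite{GK}. Taking the Fourier coefficient of $t^{m-1}$ on circles $|t|\uparrow\tilde\rho(z)$, we get
\[
\tilde\rho^\lambda K_m=\pi\sum_{j=0}^nA_j\tilde\rho^j\,\frac{(m+n-j)!}{m!\,(n+1-j)!}+O(\rho^{n+1}/m).
\]
Hence $\ep_{-\lambda\log\rho_h}=P(h,\cdot)+O(h^{n+1}\rho^{n+1})$, with $P$ smooth on $[0,h_0]\times\bar\Omega$.

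Suppose that $\rho_h=\rho_F$ at $h=0$. By (a), $P(0,\cdot)=1$ and $\de_hP(0,\cdot)=\frac12S(-\log\rho_F)$, and the latter is $-\frac12n(n+1)+O(\rho^{n+1})$. So for $k<\ell$, the $k$-th boundary Taylor coefficient $q_h$ of $P-c_\lambda$ is smooth in $h$ and is $O(h^2)$. On the other hand $m_k$ is rational in $h$, with
\[
m_k=-\tfrac12\mu(\mu+n+1)h+O(h^2).
\]
Thus the correction $v=-q_h/(c_\lambda m_k)$ of Lemma \ref{formal} is smooth in $h$ and vanishes at $h=0$. Start from the constant family $\rho_F$ and make these corrections for $k=1,\dots,\ell-1$.
\end{proof}

\begin{lem}\label{approx}
For every $N$ there are $s>n/2$ and $u_0,\dots,u_N=O_\infty(\rho^s)$, with $u_0=\Phi_*+\log\rho_F$, such that $\Phi^N_h=-\log\rho_h+\sum_{j=0}^Nh^ju_j$ satisfies
\[
\ep_{\lambda\Phi^N_h}=c_\lambda+O_\infty(h^N\rho^s).
\]
\end{lem}

\begin{proof}
Let $n/2<s_1<\ell$. Suppose that $u_0$ is as stated and that $u_1,\dots,u_N$ are any functions which are $O_\infty(\rho^{s_1})$. Put $e=\ep_{\lambda\Phi_h^N}-c_\lambda$. By (a), $e$ has an expansion $\sum e_jh^j$, uniformly with all derivatives, and $e_0=e_1=0$.

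We claim that for every $s<s_1$ and every $M$,
\begin{equation}\label{weighted}
e_j=O_\infty(\rho^s),\qquad e-\sum_{j<M}e_jh^j=O_\infty(h^M\rho^s).
\end{equation}
Put $u=\sum h^ju_j$. Along the segment $-\log\rho_h+\tau u$, $0\le\tau\le1$, the derivative of $\log\ep$ is $\mathcal B_\tau(\lambda u-\Delta_\tau u)-\lambda u$, where $\mathcal B_\tau$ is the Berezin transform. By (b), $\mathcal B_\tau(\rho^{s_1})\le C\rho^{s_1}$ for large $\lambda$, since $\log\rho$ is Lipschitz and volumes grow at most exponentially. With Lemma \ref{uniform} this gives $|e|\le C\lambda\rho^{s_1}$.

At a point near $\de\Omega$, use this bound for $\lambda=L,2L,\dots,ML$, where $L=\lceil\rho^{-\gamma}\rceil$. Inverting a Vandermonde matrix, we get $e_j=O(L^{j+1}\rho^{s_1}+L^{j-M})$. Choosing $\gamma$ small and then $M$ large gives $e_j=O(\rho^s)$.

A remainder of very high order $M'$ is both $O(h^{M'})$ and $O(\lambda\rho^{s'})$, for any $s'\in(s,s_1)$. A geometric mean of these bounds is $O(h^M\rho^s)$. Derivatives are estimated by interpolation in the charts, since all higher derivatives obey the unweighted bounds. This proves \eqref{weighted}.

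Adding $h^ju_j$, with $j\ge1$, changes $e$ by $h^{j+1}\mathcal Du_j+O(h^{j+2})$. Here $\mathcal D=-\frac12\Delta(\Delta-n-1)$ is the linearization of $S/2$ at $\Phi_*$. Both of its factors are invertible on the functions which are $O_\infty(\rho^s)$, for $n/2<s<n$. Indeed, \eqref{cheeger} provides an $L^2$ solution, which tends to $0$ at $\de\Omega$ by local estimates. The barrier $\Delta\rho^s=(s(s-n)+o(1))\rho^s$ and Schauder estimates then give the decay.

So we can solve $\mathcal Du_j=-e_{j+1}$ for $j=1,\dots,N$ in turn, lowering $s$ slightly at each step. The lemma follows from \eqref{weighted}.
\end{proof}

\begin{prop}\label{limit}
Let $\lambda\Phi_\lambda$ be the solution of Theorem \ref{dirichlet} for $r=\rho_F$. Then $\Phi_\lambda=\Phi_*+hv+O_\infty(h^2)$ for some function $v=O_\infty(1)$.
\end{prop}

\begin{proof}
Define $\kappa$, $\psi_0$, $G$ and $F$ as in Section \ref{balsec}, starting from $\hilb_{\lambda\Phi_h^N}$. By Lemma \ref{approx}, $\|G_0\|_2\le Ch^{N-n/2}$. The metrics $\omega_0$ have bounded geometry uniformly in $\lambda$, so \eqref{cauchy} holds with uniform constants in charts of unit size for $\omega_0$. As $h\omega_0$ is close to the Einstein metric, $\Ric\le-\delta h\,\omega_0$ on all of $\Omega$. Also the second inequality in \eqref{cheeger} holds with constant $C/h$.

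These properties persist for $\omega_{e^A}$ if $\|A\|_2\le\delta h$, with $\delta$ small. For such $A$, repeat the proof of Lemma \ref{hessian} with $\chi=1$ and $\Theta(s)=s^2$. It gives $\int|X|^2\le Ch^{-2}\int\nu^2$ and $\int w^2\le Ch^{-1}\int|X|^2$. Hence
\[
F(e^A)\ge\delta h^3\|A\|_2^2-\|G_0\|_2\|A\|_2 .
\]
For large $N$ it follows that the convex function $F$ has its minimum at a point $Q=e^A$ with $\|A\|_2\le Ch^{N-n/2-3}$.

The function $\psi_Q-\log c_\lambda$ is admissible and balanced and has the prescribed boundary values. By uniqueness it equals $\lambda\Phi_\lambda$. By \eqref{cauchy}, the $k$-th derivatives of $\Phi_\lambda-\Phi_h^N$, measured in the Einstein metric, are $O(h^{N-n/2-3-k/2})$. Since $N$ is arbitrary, and $\Phi^N_h$ is smooth in $h$ and equals $\Phi_*$ at $h=0$, the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On a homogeneous factor take $\Phi_\lambda=\Phi$, which satisfies (1) and (2) for all large real $\lambda$ by \cite{LM1}. On a strictly pseudoconvex factor take the solution of Theorem \ref{dirichlet} for $r=\rho_F$, divided by $\lambda$. On the product take the sum of these potentials. Kernels multiply and diastases add, so (i) holds. Proposition \ref{limit} gives (ii).

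For (iii) let $\hbar=h/2\pi$. Let $\A_\hbar$ consist of the covariant symbols
\[
\sigma(T)(x)=\bigl(TK'(\cdot,x)\bigr)(x)\big/K'(x,x)
\]
of the bounded operators $T$ on $\hilb_{\lambda\Phi_\lambda}$, where $K'$ is the kernel of this space. An operator is determined by its symbol, so composition defines the product $*$.

By Proposition \ref{limit}, the weight of $\hilb_{\lambda\Phi_\lambda}$ is that of $\hilb_{\lambda\Phi}$ times a function $a_h=e^{-v}+O(h)$, where $v$ is bounded with bounded derivatives. So the two spaces coincide as sets, and their norms are uniformly equivalent. Let $T_f$ and $k_x$ denote the Toeplitz operators and the normalized kernels of $\hilb_{\lambda\Phi}$. Then
\[
\sigma(T)(x)=\frac{\sy{TT_{a_h}^{-1}k_x,k_x}}{\sy{T_{a_h}^{-1}k_x,k_x}} .
\]
In particular $|\sigma(T)|\le C\|T\|$. By (b), $\|(T_f-f(x))k_x\|\to0$ uniformly in $x$, for every bounded Lipschitz function $f$. Applying this to $f$ and to $e^{-v}$, we get $\sigma(T_f)\to f$.

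Let $\A$ consist of the symbols of the families of operators which have an expansion $\sum h^jT_{f_j}$ in norm, with each $f_j$ smooth and constant outside a compact set. Such a family of symbols tends to $f_0$, and these limits separate points. By (c), $\A$ is closed under products and under $\hbar^{-1}[\cdot,\cdot]$, and the correspondence principle holds.
\end{proof}

\begin{rmk}\label{needed}
Suppose that $\Omega$ is strictly pseudoconvex and that $\lambda\Phi_*$ is balanced for infinitely many integers $\lambda$. Then $a_2$ is constant by (a). For an Einstein metric, $a_2$ is $\frac1{24}|R|^2$ plus a constant \cite{Lu}, so the trace-free part of the curvature tensor $R$ has constant norm. This norm tends to $0$ at $\de\Omega$, so the holomorphic sectional curvature is constant and $\Omega$ is covered by the ball. The coherent states map of $\Omega$ lifts to a \K\ immersion of the ball into $\C P^\infty$. By Calabi's rigidity theorem \cite{calabi} this is the standard immersion, which is injective. Hence $\Omega$ is biholomorphic to the ball.
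\end{rmk}

\medskip\noindent{\bf Final remark.}
On a strictly pseudoconvex domain the metrics $dd^c\Phi_\lambda$ are biholomorphic invariants. This follows from the uniqueness in Theorem \ref{dirichlet}, since biholomorphisms extend smoothly to the boundary \cite{F}. Uniqueness is proved here only among admissible potentials, and convergence only along the integers. We do not know whether Theorem \ref{main} holds on weakly pseudoconvex domains. The first difficulty there is to find a starting point for which $G_0$ is Hilbert--Schmidt, as provided here by Lemma \ref{formal}.

\end{document}
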